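# Pure point spectrum of Floquet Hamiltonians at every frequency and almost every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Floquet Hamiltonians $-i\partial_t+H+V(\omega t)$ with no arithmetic condition on the frequency $\omega>0$ and no smallness condition on $V$. Let $H=-\Delta$ on any flat torus, let $V$ be any smooth potential, and attach one coupling constant to each lattice direction. We show that the spectrum is pure point for almost every choice of the couplings. For an abstract $H$ with growing gaps and a single coupling constant, the same holds outside a set of Hausdorff dimension zero, provided the second Rayleigh–Schrödinger coefficient of the $k$-th level is not smaller than a power of $1/k$. This condition cannot be dropped, and it holds for a particle in a box. For the pulsed rotor and the forced quartic oscillator we also prove that all Sobolev norms stay bounded.

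## 1. Introduction

A quantum system with a time-periodic Hamiltonian is governed by the Floquet Hamiltonian of Howland [19] and Yajima [27]. All its trajectories are precompact exactly when this operator has pure point spectrum [14]. For a confined particle the unperturbed Floquet spectrum is typically dense in $\mathbb R$, so stability under a periodic force is a small divisor problem.

Bellissard [4] treated the weakly pulsed rotor by a KAM iteration. The method was extended to the harmonic oscillator by Combescure [9], to operators with growing gaps by Duclos and Šťovíček [11], to anharmonic oscillators in [2, 23], and to tori of any dimension by Eliasson and Kuksin [13]. In all these theorems the coupling is small and a set of frequencies is discarded. The recent all-coupling theorem of Shi and Wen [25], for a lattice operator attached to the kicked rotor, also requires a typical frequency.

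Much less is known when the frequency is prescribed. Growing gaps exclude absolutely continuous spectrum [20, 21, 24], and Sobolev norms grow at most like $t^\varepsilon$ on tori and for anharmonic oscillators [7, 6, 3]. Howland [20] obtained pure point spectrum by randomizing the eigenvalues of $H$, which takes one out of the class of Schrödinger operators. Wang [26] proved boundedness of Sobolev norms for a particular resonant potential on the circle.

Duclos, Šťovíček and Vittot [12] fixed a Diophantine frequency and varied the coupling constant $\beta$. They proved that a single eigenvalue with non-zero second Rayleigh–Schrödinger coefficient persists on a set of couplings having density one at $\beta=0$. At about the same time Hone, Ketzmerick and Kohn [18] argued that, for a driven particle in a box, all Floquet states survive for almost every amplitude. Their argument rests on unproved assumptions about the widths of avoided crossings and the slopes of the crossing levels.

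Here we obtain the whole spectrum, at almost every coupling of any size, for every frequency. The difficulty is the lack of transversality. High levels barely move with $\beta$, and nothing evident prevents a low level from following one of them along an interval. We do not try to exclude this. Instead we use the fact that algebraic curves which are very close at a typical point have close derivatives there. For almost every coupling, each spectral value thereby acquires a slope and a curvature, which it shares to high precision with every level resonating with it. A level of momentum $k$, however, has a ponderomotive shift of order $\beta^2/|k|^2$. This tends to zero, but only polynomially, and so no spectral value can resonate with infinitely many levels.

Several tools are borrowed. Critical sites and the use of curvature come from [12], adiabatic iteration from [20, 24], clustering and algebraic counting from Bourgain [7, 8], and the treatment of generalized eigenfunctions from [16]. The splitting of a potential by directions is that of [15], and limits of densities on tori are studied in [1].

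The results are stated in Section 2. Section 3 contains the lemma on algebraic curves. Sections 4 and 5 treat flat tori, and Sections 6–8 treat systems with one degree of freedom. Appendix A checks our hypothesis for a particle in a box, and Appendix B shows that it cannot be omitted.

## 2. The problem and the results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $D=-i\partial_\theta$ and $T=2\pi/\omega$. The Floquet Hamiltonian of $H+V(\omega t)$ is
$$K=\omega D+H+V(\theta)\quad\text{in }L^2(\mathbb T;\mathcal H).$$
It is pure point if and only if the propagator $U$ over one period is pure point [19, 27]. **Throughout, $\omega>0$ is arbitrary and fixed.**

Let $\mathbb X$ be a flat torus of dimension $d$ with dual lattice $\mathbb L$, and let
$$V(\theta,x)=\sum_{m\in\mathbb L}c_m(\theta)e^{im\cdot x}$$
be real and smooth. The term $c_0$ only contributes a phase to the evolution, and we omit it. A *direction* is a line $\ell=\ell(m)=\mathbb Rm$ with $0\neq m\in\mathbb L$. Put
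$$V_\ell=\sum_{0\ne m\in\ell\cap\mathbb L}c_m(\theta)e^{im\cdot x},\qquad V_\beta=\sum_\ell\beta_\ell V_\ell .$$

**Theorem 2.1.** *Let the $\beta_\ell$ be independent, uniformly bounded real random variables with absolutely continuous laws. Then almost surely $\omega D-\Delta+V_\beta$ has an orthonormal basis of smooth eigenfunctions.*

If only finitely many $V_\ell$ are non-zero, the conclusion thus holds for Lebesgue almost all values of their couplings. This covers potentials that are trigonometric polynomials in $x$, and any finite number of driven rotors with smooth pair interactions. On the circle there is only one coupling constant.

Next we take the setting of [12]. Let $H$ have an orthonormal eigenbasis $\{e_k\}_{k\ge1}$ whose eigenvalues satisfy
$$E_{k+1}-E_k\ge c\,(k+1)^\alpha,\qquad c,\alpha>0, \tag{2.1}$$
and let $V(\theta)$ be bounded and symmetric. Write $V(n,j,k)$ for the $n$-th Fourier coefficient of $\langle e_j,V(\theta)e_k\rangle$, and $g_k=\min_{j\ne k}|E_j-E_k|$. Define
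$$\lambda_2(k)=\sum_{j\ne k}\ \sum_{|n|\omega\le g_k/2}\frac{|V(n,j,k)|^2}{E_k-E_j-n\omega}. \tag{2.2}$$
This is the second Rayleigh–Schrödinger coefficient of the $k$-th level, cut off so that it contains no small denominators.

**Theorem 2.2.** *Assume (2.1), and assume that for some $L>0$*
$$|\lambda_2(k)|\ge k^{-L}\quad\text{for all large }k. \tag{2.3}$$
*For every $s>0$ there is $r=r(\alpha,L,s)$ such that, if $V$ is strongly $C^r$, then $\omega D+H+\beta V$ is pure point for all real $\beta$ outside a set of Hausdorff dimension at most $s$. If $V\in C^\infty$, the exceptional set has dimension zero.*

In the following three models no hypothesis of this kind is needed.

**Theorem 2.3.** *Let $V$, $V_0$ and $f$ be real and smooth. For each of the Hamiltonians*

1. *$-\partial_x^2+V_0(x)+\beta V(\omega t,x)$ on $[0,\pi]$, with Dirichlet conditions,*
2. *$-\partial_x^2+\beta V(\omega t,x)$ on the circle,*
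3. *$-\partial_x^2+x^4+\beta f(\omega t)\,x$ on $\mathbb R$,*

*the Floquet spectrum is pure point for all $\beta$ outside a set of Hausdorff dimension zero. In cases 2 and 3, outside such a set, all solutions satisfy*
$$\sup_{t\in\mathbb R}\|(1+H)^\sigma u(t)\|\le C_\sigma\|(1+H)^\sigma u(0)\|\qquad(\sigma\ge0),$$
*where $H$ is the Hamiltonian at $\beta=0$.*

Case 1 contains the class considered in [18] and gives the spectral form of the prediction made there. Case 2 is Bellissard's rotor, and case 3 is the quantum Duffing oscillator. For $d\ge2$ we prove neither a uniform Sobolev bound nor a result with one common coupling constant for several directions.

Below, $N$ always denotes a large power of two, and $O(N^{-\infty})$ means $O(N^{-q})$ for every $q$.

## 3. Close eigenvalue curves have close derivatives

Let $A(\beta)$ be a matrix polynomial, Hermitian for real $\beta$. By Rellich's theorem [22], its eigenvalues can be enumerated, with multiplicity, by real analytic functions on $\mathbb R$. We call them *branches*. Outside the discrete set where distinct branches meet, every normalized eigenvector $\phi$ with eigenvalue $a(\beta)$ satisfies
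$$a'(\beta)=\langle\phi,A'(\beta)\phi\rangle. \tag{3.1}$$

**Lemma 3.1.** *Let $a,b$ be branches of two such polynomials $A,B$, of size at most $n$ and degree at most $q$, where $q\geq1$. Let $c\in\mathbb R$, $j\in\{1,2\}$ and $\varepsilon,\delta>0$. Then*
$$\{\beta:\ |a-b-c|\le\varepsilon,\ |a^{(j)}-b^{(j)}|>\delta\}$$
*is covered by at most $14q^2n^4$ intervals of length at most $2(\varepsilon/\delta)^{1/j}$.*

*Proof.* The function $f=a-b-c$ is an eigenvalue of $A\otimes1-1\otimes B-c$. Being analytic, it satisfies $p(\beta,f(\beta))=0$ for an irreducible polynomial $p(\beta,y)$ of degree at most $h=qn^2$. The derivative $p_y$ is coprime to $p$, so it does not vanish identically on the graph of $f$. Implicit differentiation gives $p_y^3f^{(j)}=r$ on the graph, with a polynomial $r$ of degree at most $3h$.

If $f^{(j)}\equiv\pm\delta$, the set in question is empty. Otherwise the polynomials $r\mp\delta p_y^3$ are coprime to $p$, and by Bézout's theorem $|f^{(j)}|=\delta$ at no more than $6h^2$ points. Hence $\{|f^{(j)}|>\delta\}$ has at most $7h^2$ components. In each component, $\{|f|\le\varepsilon\}$ is a union of at most two intervals on which $f$ is monotone. On such an interval of length $l$ we have $2\varepsilon\ge\delta l^j/j!$, as in [12, Lemma 7.3]. ∎

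## 4. Flat tori: critical sites and finite boxes

In this section and the next, $K=\omega D-\Delta+V_\beta$ and $|\beta_\ell|\le\beta_*$.

Let $\mathbb L'$ be the group generated by those $m$ with $c_m\not\equiv0$. We may assume $\mathbb L'\ne0$. In Fourier variables $K$ is a direct sum, over the cosets $p_0+\mathbb L'$, of operators in $\ell^2(\mathcal Z)$, where $\mathcal Z=\mathbb Z\times(p_0+\mathbb L')$. We treat one summand. It acts as multiplication by
$$F_z=n\omega+|p|^2,\qquad z=(n,p),$$
plus convolution with $\hat V_\beta$, and $|\hat V_\beta|\le\beta_*|\hat V|$. Conjugation by $e^{i\theta}$ shifts $K$ by $\omega$, so it suffices to study the spectrum in $[0,\omega]$.

Put $w(z)=(1+|z|)^{d+1}$. A *generalized eigenfunction* is a non-zero solution of $K\psi=\lambda\psi$ with $|\psi|\le w$. Since $w^{-1}\in\ell^2$, one exists for spectrally almost every $\lambda$ [5]. It is therefore enough to prove that, almost surely, all generalized eigenfunctions with $\lambda\in[0,\omega]$ decay faster than any power. The spectral measure is then carried by the countable set of eigenvalues, and the eigenfunctions are smooth.

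Define the critical set
$$\mathcal S=\Big\{z\in\mathcal Z:\ |F_z|\le\omega+1+2\beta_*\sum_y w(y)|\hat V(y)|\Big\}.$$

**Lemma 4.1.** *Let $|\lambda|\le\omega+1$ and $|\psi|\le w$. Suppose that $(K-\lambda)\psi=0$ at every site where $\psi\neq0$. Then, for every $q$,*
$$|\psi(z)|\le C_q\,w(z)\,(1+\operatorname{dist}(z,\mathcal S))^{-q}.$$

*Proof.* Put $u=|\psi|/w$. Since $w(y)\le w(z)w(z-y)$, the equation gives $u\le\pi*u$ outside $\mathcal S$, where $\pi\ge0$ decays rapidly and has sum $1/2$. Let $m(R)$ be the supremum of $u$ over the sites at distance at least $R$ from $\mathcal S$. Then $m\le1$, and for $R>0$
$$m(R)\le\tfrac12m(R-R')+O(R'^{-\infty}).$$
Iterate this $\lfloor\sqrt R\rfloor$ times with $R'=\sqrt R$. ∎

We use Bourgain's clustering lemma, in the form proved for all flat tori by Berti and Maspero [6, Theorem 2.1]. There are $\delta\in(0,1)$ and a partition of $\mathbb L$ into finite sets $\Omega$ such that

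- $|p-p'|\le C(|p|+|p'|)^{1/2}$ when $p,p'$ lie in the same set;
- $|p-p'|+\big||p|^2-|p'|^2\big|\ge c(|p|+|p'|)^\delta$ when they lie in different sets.

Let $N_\Omega=\max_{p\in\Omega}|p|$ and $\mathcal S_\Omega=\{(n,p)\in\mathcal S:p\in\Omega\}$. On $\mathcal S$ we have $n\omega=-|p|^2+O(1)$. Therefore, for $\Omega\ne\Omega'$ and large $N_\Omega$,
$$\operatorname{dist}(\mathcal S_\Omega,\mathcal S_{\Omega'})\ge c'N_\Omega^\delta. \tag{4.1}$$

The *boxes of order $N$* are the following subsets of $\mathcal Z$:

- the $N^{\delta/2}$-neighbourhood $\Lambda^N$ of the union of all $\mathcal S_\Omega$ with $N_\Omega\le N$;
- for $N<N_\Omega\le2N$, the $N^{\delta/2}$-neighbourhood $\Lambda_\Omega$ of $\mathcal S_\Omega$.

They lie in $\{|z|\le CN^2\}$, and their number and sizes are polynomially bounded in $N$. The boxes $\Lambda^N$ increase to $\mathcal Z$. We write $K_\Lambda$ for the restriction of the matrix $K$ to $\Lambda$, and extend its eigenvectors by zero.

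**Lemma 4.2.** *Let $\Lambda$ be a box of order $N$. Let $\psi$ be a generalized eigenfunction, or a normalized eigenvector of $K_\Lambda$, with eigenvalue $|\lambda|\le\omega+1$. Then $\|(K-\lambda)1_\Lambda\psi\|=O(N^{-\infty})$, uniformly.*

*Proof.* The norm is at most the sum of $\beta_*|\hat V(z-y)||\psi(y)|$ over pairs $z,y$ of which exactly one lies in $\Lambda$. Pairs with $|z-y|>\frac12N^{\delta/2}$ contribute $O(N^{-\infty})$ by the decay of $\hat V$. For the other pairs, (4.1) gives $\operatorname{dist}(y,\mathcal S)\ge\frac12N^{\delta/2}$, and Lemma 4.1 applies. ∎

**Lemma 4.3.** *There is $\gamma>0$ such that almost surely, for each $\ell$, the following holds for all large $N$. If $\phi,\phi'$ are normalized eigenvectors for two boxes of order $N$ or $2N$, and their eigenvalues differ by at most $N^{-\gamma}$, then*
$$|\langle\phi,V_\ell\phi\rangle-\langle\phi',V_\ell\phi'\rangle|<2N^{-3}.$$

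*Proof.* The set of $\beta$ where this fails at a given $N$ is closed. Fix all couplings except $\beta_\ell$. Each $K_\Lambda$ is then affine in $\beta_\ell$, with derivative the restriction of $V_\ell$. By (3.1) and Lemma 3.1 with $j=1$, failure occurs on a set of $\beta_\ell$ of Lebesgue measure at most $N^{C-\gamma}$, where $C$ does not depend on $\gamma$. Take $\gamma=C+1$. Apply the Borel–Cantelli lemma on each line, and then Fubini's theorem. ∎

**Proposition 4.4.** *Almost surely the following is true. If a generalized eigenfunction with $\lambda\in[0,\omega]$ does not decay rapidly, then there are unit vectors $\phi_i$, real numbers $\lambda_i$ and $\tau_\ell$, and points $k_i\in p_0+\mathbb L'$ with $|k_i|\to\infty$, such that*

(a) *$\phi_i$ has finite support, contained in $\{|p-k_i|\le C|k_i|^{1/2}\}$;*

(b) *$\|(K-\lambda_i)\phi_i\|=O(|k_i|^{-\infty})$;*

(c) *$\langle\phi_i,V_\ell\phi_i\rangle=\tau_\ell+O(|k_i|^{-3})$ for each $\ell$.*

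*Proof.* Let $\psi$ be the generalized eigenfunction. For large $N$, the norm of $1_{\Lambda^N}\psi$ is bounded below. By Lemma 4.2, $K_{\Lambda^N}$ has a normalized eigenvector $\phi^N$ with eigenvalue $\lambda+O(N^{-\infty})$. Applying Lemma 4.3 to consecutive orders, we find numbers $\tau_\ell$ with
$$\langle\phi^N,V_\ell\phi^N\rangle=\tau_\ell+O(N^{-3}).$$

Call a box $\Lambda_\Omega$ of order $N$ *resonant* if $K_{\Lambda_\Omega}$ has an eigenvalue within $\frac12N^{-\gamma}$ of $\lambda$. On a non-resonant box, Lemma 4.2 gives $\|1_{\Lambda_\Omega}\psi\|=O(N^{-\infty})$. Every large site $z$ either lies in some $\Lambda_\Omega$ or is at distance at least $|z|^{\delta/8}$ from $\mathcal S$. So, by Lemma 4.1, $\psi$ would decay rapidly if only finitely many boxes were resonant.

Hence infinitely many are resonant. Let $\phi_i$ be the corresponding eigenvectors, and choose $k_i$ in the corresponding clusters. Property (a) follows from the size of the clusters, and (b) from Lemma 4.2. Property (c) follows from Lemma 4.3, by comparison with $\phi^N$. ∎

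## 5. Densities at high energy, proof of Theorem 2.1

We show that, almost surely, no sequence with properties (a)–(c) exists. Suppose one does, and regard the $\phi_i$ as functions on $\mathbb T\times\mathbb X$. After passing to a subsequence, $k_i/|k_i|$ tends to a unit vector $v$, and $|\phi_i|^2$ tends weakly to a probability measure $\rho$. We drop the index $i$. Gradients of functions on $\mathbb T\times\mathbb X$ are taken in $x$.

**Lemma 5.1.** *Let $\ell$ be a direction not orthogonal to $v$, and let $Y=e^{i(n\theta+m\cdot x)}$ with $0\ne m\in\ell\cap\mathbb L$. Then*
$$\lim|k|^2\langle\phi,Y\phi\rangle=\frac1{2(m\cdot v)^2}\int\nabla Y\cdot\nabla V_\beta\,d\rho. \tag{5.1}$$
*Moreover $|k|^2|\langle\phi,Y\phi\rangle|\le C_\ell(|n|+|m|)^4$ along the sequence.*

*Proof.* The bound is trivial if $|n|+|m|>|k|^{1/2}$, so assume the opposite. Let $\chi(p)=\chi_0((p-k)/|k|)$, where $\chi_0$ is smooth, equals $1$ near zero, and is supported in the ball of radius $|m\cdot v|/(2|m|)$. This radius depends only on $\ell$. Consider the Fourier multiplier
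$$b(p)=\frac{\chi(p)}{n\omega+2m\cdot p+|m|^2}.$$
For large $|k|$ the denominator is at least $c_\ell|m||k|$ in modulus on the support of $\chi$. Thus $|\nabla^jb|\le C_\ell|k|^{-1-j}$ for $j\le2$.

We have $[K,Yb]=Y\chi+Y[V_\beta,b]$. By (a), $\chi\phi=\phi$, and by (b) the expectation of $[K,Yb]$ is $O(|k|^{-\infty})$. Hence
$$\langle\phi,Y\phi\rangle=\langle\phi,Y[b,V_\beta]\phi\rangle+O(|k|^{-\infty}).$$
The commutator $[b,V_\beta]$ has matrix $(b(p')-b(p))\hat V_\beta(z'-z)$, so its norm is at most $C_\ell|k|^{-2}$. This proves the bound.

For fixed $n,m$, property (a) shows that $|k|^2\nabla b(p)\to-m/(2(m\cdot v)^2)$ uniformly on the support of $\phi$. Taylor's formula now gives
$$|k|^2[b,V_\beta]\phi=\frac{i\,m\cdot\nabla V_\beta}{2(m\cdot v)^2}\,\phi+o(1)$$
in norm, and (5.1) follows. ∎

*Proof of Theorem 2.1.* Lemma 5.1 implies that
$$\int e^{i(n\theta+m\cdot x)}\,d\rho=0\qquad\text{whenever }m\cdot v\ne0. \tag{5.2}$$
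Since $[K,e^{in\theta}]=n\omega e^{in\theta}$, property (b) shows that the $\theta$-marginal of $\rho$ is uniform. In particular the support of $\rho$ projects onto all of $\mathbb T$.

Let $\ell$ be a direction not orthogonal to $v$. By Lemma 5.1 and dominated convergence, $|k|^2\langle\phi,V_\ell\phi\rangle$ has a finite limit. In (c) this forces $\tau_\ell=0$, and then (c) shows that the limit is zero. For $\xi\ne0$ put
$$V^\xi=\sum_{m\cdot v=\xi}\beta_{\ell(m)}c_m(\theta)e^{im\cdot x}.$$
By (5.1) and (5.2), the vanishing of the limit reads
$$\sum_{0\ne m\in\ell\cap\mathbb L}\frac1{(m\cdot v)^2}\int\nabla\big(c_me^{im\cdot x}\big)\cdot\nabla\overline{V^{m\cdot v}}\,d\rho=0. \tag{5.3}$$

The vector $v$ lies in the real span of $\mathbb L'$. So there is $m_0$ with $c_{m_0}\not\equiv0$ and $\xi_0=m_0\cdot v\ne0$. Let $\Xi$ be the set of those numbers $m\cdot v$, $m\in\mathbb L$, which are rational multiples of $\xi_0$. It is a finitely generated subgroup of $\xi_0\mathbb Q$, hence cyclic, and its non-zero elements are bounded away from zero.

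Multiply (5.3) by $\beta_\ell$ and sum over the directions $\ell(m)$ with $0\neq m\cdot v\in\Xi$. The sum converges absolutely and gives
$$\sum_{0\ne\xi\in\Xi}\xi^{-2}\int|\nabla V^\xi|^2\,d\rho=0.$$
Thus $\nabla V^{\xi_0}=0$ on the support of $\rho$. Since $v\cdot\nabla V^{\xi_0}=i\xi_0V^{\xi_0}$, also $V^{\xi_0}=0$ there.

Choose $\theta_0$, depending only on $m_0$, with $c_{m_0}(\theta_0)\ne0$. Let $G=\mathbb L\cap v^\perp$. The frequencies of $V^{\xi_0}$ lie in $m_0+G$, and this coset meets $\ell(m_0)$ only at $m_0$. Hence
$$\frac{V^{\xi_0}(\theta_0,x)}{c_{m_0}(\theta_0)e^{im_0\cdot x}}=\beta_{\ell(m_0)}+u(x),$$
where the smooth function $u$ is determined by $m_0$, $G$ and the other couplings. The support of $\rho$ contains a point $(\theta_0,x)$, and at this $x$ the right-hand side vanishes together with its gradient. So $-\beta_{\ell(m_0)}$ is a critical value of $\operatorname{Re}u$.

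For given $m_0$ and $G$ this is a closed condition on $\beta$, and it has probability zero by the theorems of Sard and Fubini. There are only countably many pairs $(m_0,G)$. Together with Proposition 4.4, this proves the theorem. ∎

## 6. A criterion in terms of quasi-modes

With one degree of freedom, the curvature of a level identifies its energy scale, and this gives more precise results.

Let $\{e_k\}_{k\ge1}$ be an orthonormal basis and $P_N$ the projector onto its first $N$ vectors. Put $\|u\|_\sigma^2=\sum k^{2\sigma}|\langle e_k,u\rangle|^2$. Let $U(\beta)$ be unitary and smooth in norm on a compact interval $J$.

We say that $U$ has *quasi-modes of order $M$* if there are a norm-smooth family $W(\beta)$ with $\|W-1\|\le\frac12$, and real polynomials $\nu_k(\beta)$ of bounded degree, such that on $J$
$$\|(U-e^{-i\nu_k})We_k\|\le Ck^{-M},\qquad|\nu_k'|\le C,\qquad|\nu_k''|\le Ck^{-\alpha}. \tag{6.1}$$

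**Proposition 6.1.** *Given $L\ge\alpha>0$ and $s,\sigma>0$, there is $M$ with the following property. If $U$ has quasi-modes of order $M$, there is a set $\mathcal E$ of Hausdorff dimension at most $s$ such that, for $\beta\in J\setminus\mathcal E$:*

(i) *if $|\nu_k''(\beta)|\ge k^{-L}$ for all large $k$, then $U(\beta)$ is pure point;*

(ii) *if in addition $|\nu_k''(\beta)|\ge ck^{-\alpha}$ for all large $k$, then $\sup_{t\in\mathbb Z}\|W^*U^tu\|_\sigma\le C\|W^*u\|_\sigma$.*

*Proof.* Put $\gamma=L+1+18/s$, and choose an integer $M$ with
$$(M-2)\frac{\alpha}{2L}\ge\gamma+\sigma+1. \tag{6.2}$$

*Step 1. Polynomial models.* Let $\Pi_N$ be the orthogonal projector onto $(\operatorname{Ran}W(1-P_N))^\perp=\operatorname{Ran}W^{*-1}P_N$. These projectors increase to the identity. Put $\Theta=\operatorname{diag}(e^{-i\nu_k})$. By (6.1),
$$(U^{\pm1}W-W\Theta^{\pm1})(1-P_N)=O(N^{1-M}).$$
So the range of $1-\Pi_N$ is invariant under $U^{\pm1}$ up to this error, and $[U,\Pi_N]=O(N^{1-M})$.

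Let $\iota_N$ be the isometric factor in the polar decomposition of $W^{*-1}P_N$. It maps $\mathbb C^N$ onto $\operatorname{Ran}\Pi_N$. The matrix $\iota_N^*U\iota_N$ is unitary up to $O(N^{1-M})$; let $U_N$ be its unitary factor. Every $\beta$-derivative of $\iota_N$ and $U_N$ is bounded uniformly in $N$.

Divide $J$ into $N^2$ equal intervals. On each of them, the $N$ eigenvalues of $U_N$ stay at distance at least $1/N$ from some fixed point of the unit circle. The Cauchy integral for the logarithm then gives $U_N=e^{-iA}$, with $A$ Hermitian, $\|A\|\le4\pi$ and $\|\partial_\beta^jA\|\le C_jN^{j+1}$. Let $A_N$ be the Taylor polynomial of $A$ of degree $M$ on that interval. Its error is $O(N^{-M})$, so
$$U\iota_N=\iota_Ne^{-iA_N}+O(N^{1-M}). \tag{6.3}$$

Put $Q_N=\Pi_{2N}-\Pi_N$ and $\jmath_N=\Pi_{2N}W(P_{2N}-P_N)$. For $u\in\operatorname{Ran}(P_{2N}-P_N)$, the norm $\|\jmath_Nu\|$ is the distance from $Wu$ to $\operatorname{Ran}W(1-P_{2N})$, which is at least $\frac12\|u\|$. Hence $\jmath_N$ maps this space onto $\operatorname{Ran}Q_N$ with inverse bounded by $2$. If $\Theta_N$ is the block of $\Theta$ with $N<k\le2N$, then
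$$U\jmath_N=\jmath_N\Theta_N+O(N^{1-M}). \tag{6.4}$$

*Step 2. Matching of eigenvalues.* The square matrix $G=\iota_{2N}^*(\iota_N,\jmath_N)$ satisfies $\|G^{-1}\|\le2$ and
$$e^{-iA_{2N}}G-G(e^{-iA_N}\oplus\Theta_N)=O(N^{1-M}).$$
Write $G$ in eigenbases of the two unitary matrices. Delete the entries that connect eigenvalues more than $N^{2-M}$ apart. This changes $G$ by $O(N^{-1/2})$ in Hilbert–Schmidt norm, so the result is invertible. A non-zero term in its determinant gives a bijection from the eigenvalues of $e^{-iA_N}\oplus\Theta_N$ to those of $e^{-iA_{2N}}$ which moves each by at most $N^{2-M}$.

*Step 3. The exceptional set.* On each of the $4N^2$ intervals of the finer partition, consider the branches of $A_N$ and $A_{2N}$ and the polynomials $\nu_k$ with $N<k\le2N$. Let $\mathcal E_N$ be the set where two of these curves satisfy
$$|e^{-ia}-e^{-ib}|\le N^{-\gamma},\qquad|a''-b''|>N^{-L-1}.$$
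There are $O(N^2)$ pairs on each interval. For each pair, $a-b$ can approach only boundedly many multiples of $2\pi$. By Lemma 3.1, $\mathcal E_N$ is covered by $O(N^8)$ intervals of length $O(N^{-9/s})$. Thus $\mathcal E=\limsup\mathcal E_N$ has dimension at most $s$.

*Step 4. Separation of scales.* Fix $\beta\notin\mathcal E$ as in (i). Choose $N_0$ large, so that $\beta\notin\mathcal E_N$ for $N\ge N_0$ and $|\nu_k''|\ge k^{-L}$ for $k>N_0$.

The bijections of Step 2 arrange the branches into disjoint chains $(a_N)$. A chain starts either at one of the $N_0$ branches of $A_{N_0}$, or at some $\nu_j$ with $j>N_0$. Since $N^{2-M}\le N^{-\gamma}$, the second derivatives of consecutive members differ by at most $N^{-L-1}$. Each chain therefore has a limiting curvature $\kappa$, and $|a_N''-\kappa|\le2N^{-L-1}$.

Say that a chain *meets* $k\in(N,2N]$ if it has a member $a_N$ with $|e^{-ia_N}-e^{-i\nu_k}|\le N^{-\gamma}$. If a chain meets $k$, or starts at $\nu_k$, then $|\kappa-\nu_k''|\le3N^{-L-1}$, and hence
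$$\tfrac12|\nu_k''|\le|\kappa|\le2|\nu_k''|. \tag{6.5}$$
The numbers $\nu_k''$ are non-zero and tend to zero. So each of the $N_0$ initial chains meets only finitely many $k$. A chain starting at $\nu_j$ can meet $k$ only if $|\nu_j''|\le4|\nu_k''|$. This requires $j^{-L}\le Ck^{-\alpha}$, and in case (ii) it requires $k\le Cj$.

In case (i), let $n$ be the largest power of two not exceeding $N^{\alpha/2L}$. In case (ii), let $n=N/C_0$, where $C_0$ is a large fixed power of two. For large $N$, no chain passing through $A_n$ meets any $k\in(N,2N]$. Between orders $n$ and $N$ a chain moves by at most $2n^{2-M}$ on the circle. By (6.2),
$$\operatorname{dist}\big(\operatorname{Spec}e^{-iA_n},\operatorname{Spec}\Theta_N\big)\ge\tfrac12N^{-\gamma}. \tag{6.6}$$

*Step 5. Dynamics.* Let $\mathsf P$ be the spectral projector of $U$ for the $\frac14N^{-\gamma}$-neighbourhood of $\operatorname{Spec}\Theta_N$. Apply (6.3) and (6.4) to each eigenvector of $e^{-iA_n}$ and $\Theta_N$, and use (6.6). This gives
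$$\|\mathsf P\Pi_n\|+\|(1-\mathsf P)Q_N\|\le Cn^{2-M}N^\gamma.$$
Since $\mathsf P$ commutes with $U$, (6.2) yields
$$\sup_{t\in\mathbb Z}\|Q_NU^t\Pi_n\|\le CN^{-\sigma-1}. \tag{6.7}$$
As $n\to\infty$ with $N$, every vector in the range of some $\Pi_m$ has a precompact orbit. Such vectors are dense, so $U$ is pure point [14].

Finally, $\|(1-\Pi_N)u\|\asymp\|(1-P_N)W^*u\|$, and therefore
$$\|W^*u\|_\sigma^2\asymp\|u\|^2+\sum_NN^{2\sigma}\|(1-\Pi_N)u\|^2\asymp\|u\|^2+\sum_NN^{2\sigma}\|Q_Nu\|^2.$$
In case (ii), (6.7) gives $\|Q_NU^tu\|\le CN^{-\sigma-1}\|u\|+\|(1-\Pi_{N/C_0})u\|$. Squaring and summing with weights $N^{2\sigma}$ proves (ii). ∎

## 7. Growing gaps, proof of Theorem 2.2

Fix a compact interval $J$. The Dyson series shows that $U(\beta)$ is entire. From (2.1),
$$|E_j-E_k|\ge c'|j-k|\max(j,k)^\alpha. \tag{7.1}$$
Let $m\ge2$ be an integer, to be chosen later, and suppose $V\in C^{m+1}$.

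*Construction of quasi-modes.* Let $\Gamma_k$ equal $(H-E_k)^{-1}$ on $e_k^\perp$ and vanish on $e_k$. Starting from $\eta^0=0$, define functions of $\theta$ by
$$\mu^i=\beta\langle e_k,V(e_k+\eta^i)\rangle,\qquad\eta^{i+1}=\Gamma_k\big[(\mu^i-\omega D)\eta^i-\beta V(e_k+\eta^i)\big].$$
They are polynomials in $\beta$ whose degrees are bounded independently of $k$.

Put $R=k^{\alpha/2}$ and let $\beta$ be complex with $|\beta|\le R$. We have $\|\Gamma_k\|\le CR^{-2}$. On bounded sets, the map $\eta^i\mapsto\eta^{i+1}$ is Lipschitz from $C^{l+1}$ to $C^l$ with constant $C/R$. By induction,
$$\|\eta^i\|_{C^{m+1-i}}\le C/R,\qquad\|\eta^i-\eta^{i-1}\|_{C^{m+1-i}}\le CR^{-i}\qquad(1\le i\le m).$$
Write $\eta=\eta^m$ and $\mu=\mu^m$. Then
$$(\omega D+H+\beta V-E_k-\mu)(e_k+\eta)=(H-E_k)(\eta^m-\eta^{m+1})=O(R^{1-m}),$$
because the middle expression is the projection of the difference of two consecutive brackets.

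Let $\bar\mu$ be the mean of $\mu$ over $\theta$, and let $\eta_k$ be the value of $\eta$ at $\theta=0$. For $\beta\in J$, Duhamel's formula gives
$$\big(U-e^{-iT(E_k+\bar\mu)}\big)(e_k+\eta_k)=O(R^{1-m}).$$
Since $U$ is unitary, $\operatorname{Im}\bar\mu=O(R^{1-m})$ on $J$. Define $\nu_k=T(E_k+\operatorname{Re}\bar\mu)$, taking real parts coefficientwise. For $k>k_0$ put $We_k=e_k+\eta_k$. For $k\le k_0$ put $We_k=e_k$ and $\nu_k=0$.

On $J$ the vectors $(H-E_k)\eta_k$ are uniformly bounded. By (7.1),
$$\sum_{k>k_0}|\langle\eta_k,u\rangle|^2\le C\sum_{k>k_0}\|\Gamma_ku\|^2\le Ck_0^{-2\alpha}\|u\|^2.$$
So $W$ is a polynomial in $\beta$ with bounded coefficients, and $\|W-1\|\le\frac12$ for large $k_0$.

On the disc $|\beta|\le R$, the polynomial $\nu_k$ differs by $O(1)$ from $T(E_k+\beta V(0,k,k))$. Cauchy's estimates give
$$|\nu_k'|\le C,\qquad|\nu_k''|\le Ck^{-\alpha}\qquad(|\beta|\le R/2). \tag{7.2}$$
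Thus (6.1) holds whenever $(m-1)\alpha/2\ge M$.

*Lower bound for the curvature.* The coefficient of $\beta$ in $\eta$ is $-\sum_{i<m}(-\omega D)^i\Gamma_k^{i+1}Ve_k$. Hence the coefficient of $\beta^2$ in $\bar\mu$ is
$$-\sum_n\sum_{j\ne k}|V(n,j,k)|^2\sum_{i<m}\frac{(-n\omega)^i}{(E_j-E_k)^{i+1}}.$$
For $|n|\omega\le g_k/2$, the last sum differs from $(E_j-E_k+n\omega)^{-1}$ by $O(|n|^mg_k^{-m-1})$. For the other $n$ it is itself of that size. Since $V\in C^{m+1}$,
$$\nu_k''(0)=2T\lambda_2(k)+O(g_k^{-m-1}).$$
If $m\alpha>L$, then (2.3) gives $|\nu_k''(0)|\ge Tk^{-L}$ for large $k$.

By (7.2) and Jensen's formula, for large $k$ the polynomial $\nu_k''$ has at most $q=4L/\alpha+1$ zeros in the disc $|\beta|\le R^{1/2}$. Factorize
$$\nu_k''(\beta)=\nu_k''(0)\prod_z(1-\beta/z).$$
The zeros outside that disc are bounded in number, so on $J$ they contribute a factor of modulus at least $\frac12$. If $\beta\in J$ is at distance at least $k^{-2/s}$ from the other zeros, then
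$$|\nu_k''(\beta)|\ge k^{-L'},\qquad L'=L+1+\alpha+q\,(2/s+\alpha/4).$$
The set of $\beta$ violating this distance condition for infinitely many $k$ has dimension at most $s$.

The exponent $L'$ does not depend on $m$. Take $M$ from Proposition 6.1 for $\alpha$, $L'$, $s$ and $\sigma=1$. Then choose $m$ with $(m-1)\alpha/2\ge M$ and $m\alpha>L$, and put $r=m+1$. Part (i) of the proposition, applied to countably many intervals $J$, proves the theorem. ∎

## 8. The rotor and the quartic oscillator, proof of Theorem 2.3

Case 1 follows from Theorem 2.2 and Appendix A.

In cases 2 and 3 we verify the hypotheses of Proposition 6.1(ii) for every $M$ and $J$. For fixed $J$ and $\sigma$, the set of couplings where the conclusion fails then has dimension at most $s$ for every $s>0$. A countable union and interpolation give all couplings and all $\sigma$. The passage from multiples of $T$ to all times uses only that the propagator is locally bounded on each Sobolev space [3].

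**The rotor.** We may assume that $V$ has zero mean in $x$ and that $V\not\equiv0$. Enumerate the functions $e^{ikx}$ by increasing $|k|$. The function
$$\exp i\Big(kx-k^2t-\int_0^t\mu(\omega t')\,dt'+\Phi(\omega t,x)\Big)$$
solves the Schrödinger equation when
$$2k\Phi_x+\Phi_x^2-i\Phi_{xx}+\omega\Phi_\theta+\beta V=\mu(\theta). \tag{8.1}$$
Take $\Phi=\sum_{j=1}^Mk^{-j}\Phi_j$, with each $\Phi_j$ of zero mean in $x$, and let $\mu$ be the $x$-mean of $\Phi_x^2$. Set $2\partial_x\Phi_1=-\beta V$. Determine $\Phi_{j+1}$ recursively so that the coefficient of $k^{-j}$ in (8.1) vanishes. Each $\Phi_j$ is a polynomial in $\beta$ with smooth coefficients, and (8.1) holds up to $O(|k|^{-M})$.

As in Section 7, we obtain quasi-modes $We^{ikx}=e^{ikx+i\Phi(0,x)}$ for $|k|>k_0$, with
$$\nu_k=T(k^2+\operatorname{Re}\bar\mu),\qquad\nu_k''=\frac{T\langle V^2\rangle}{2k^2}+O(|k|^{-3}).$$
Here $\langle V^2\rangle>0$ is the mean of $V^2$ over both variables.

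Let $W$ be the identity on the modes $|k|\le k_0$. The $(j,k)$ entries of $W-1$, and of each of its $\beta$-derivatives, are $O(|k|^{-1}(1+|j-k|)^{-\infty})$. So $W$ is smooth, $\|W-1\|\le\frac12$ for large $k_0$, and $W^*-1$ gains one derivative. It follows that $W^*$ is an automorphism of every Sobolev space of non-negative order. Proposition 6.1(ii) applies with $\alpha=2$ and $L=3$.

**The quartic oscillator.** Assume $f\not\equiv0$, and let $h=\xi^2+x^4$. Let $\mathcal A_m$ consist of the Weyl operators whose symbols satisfy
$$|\partial_x^i\partial_\xi^ja|\le C_{ij}(1+h)^{(3m-i-2j)/4},$$
together with their smoothing perturbations. We use the following facts from [17] and [3, Sections 2 and 3].

- The eigenvalues of $H$ are simple, and $E_k\asymp k^{4/3}$.
- Operators in $\mathcal A_m$ are bounded from the norm $\|\cdot\|_\sigma$ to $\|\cdot\|_{\sigma-m}$. The usual symbolic calculus holds, with $\mathcal A_m\mathcal A_{m'}\subset\mathcal A_{m+m'}$ and $[\mathcal A_m,\mathcal A_{m'}]\subset\mathcal A_{m+m'-1}$. Also $H\in\mathcal A_{4/3}$ and $x\in\mathcal A_{1/3}$.
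- If $B\in\mathcal A_m$ is symmetric, its diagonal part $B^{\rm diag}$ in the eigenbasis of $H$ lies in $\mathcal A_m$. There is a symmetric $X\in\mathcal A_{m-1/3}$ with $i[H,X]-B+B^{\rm diag}\in\mathcal A_{m-1}$.

Let $\mathcal P_m$ be the space of finite sums of terms $\beta^ju(\theta)B$, with $u$ smooth and $B\in\mathcal A_m$. For symmetric $X\in\mathcal P_0$ put $\operatorname{ad}=i[X,\cdot\,]$. Then $e^{iX}Ke^{-iX}$ has the Taylor expansion $\sum_j\operatorname{ad}^jK/j!$, where
$$\operatorname{ad}K=-\omega\partial_\theta X-i[H,X]+i\beta f[X,x],\qquad\operatorname{ad}^jK\in\mathcal P_{4/3-j}\quad(j\ge1).$$

The function $\frac14\arg(\xi+ix^2)$ is smooth away from the origin, and its derivative along the flow of $h$ is $x$. Cut it off near the origin, and let $S\in\mathcal A_0$ be its quantization. Then $i[H,S]-x\in\mathcal A_{-2/3}$, and $i[S,x]$ has symbol $-x^2/(4h)$ outside a compact set.

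Start with $X=\beta fS$, which cancels the term of order $1/3$. Adding $X'\in\mathcal P_{m-1/3}$ to $X$, with $m\le0$, changes the expansion by $-i[H,X']$ modulo $\mathcal P_{m-1/3}$. We can therefore remove the off-diagonal terms order by order. After finitely many steps,
$$e^{iX}Ke^{-iX}=\omega D+H+Z+B,\qquad X\in\beta fS+\mathcal P_{-1/3},$$
where $Z\in\mathcal P_0$ is diagonal and $B$ has order $-M$. The operators $e^{\pm iX}$ are bounded in every $\|\cdot\|_\sigma$ and entire in $\beta$. So the integral remainder in Taylor's formula, which is included in $B$, is smooth in $\beta$.

The new monodromy operator is thus smooth in $\beta$. It has quasi-modes of order $M$ with $W=1$ and $\nu_k=T(E_k+\bar Z_{kk})$, where the bar denotes the mean over $\theta$.

Modulo $\mathcal P_{-1}$, the expansion equals
$$\omega D+H+\beta fx-\omega\partial_\theta X-i[H,X]+\tfrac i2\beta^2f^2[S,x].$$
The operators $x$ and $[H,X]$ have zero diagonal, and $\partial_\theta X$ has zero mean. Hence
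$$\nu_k''=-\frac{T\,\overline{f^2}}{4E_k}\langle e_k,x^2e_k\rangle+O(k^{-1}).$$
The virial identity gives $\langle e_k,x^4e_k\rangle=E_k/3$, while $\langle e_k,x^6e_k\rangle\le Ck^2$. By the Cauchy–Schwarz inequality, $\langle e_k,x^2e_k\rangle\asymp k^{2/3}$. Therefore $|\nu_k''|\asymp k^{-2/3}$, and Proposition 6.1(ii) applies with $\alpha=2/3$ and $L=1$. Conjugating back completes the proof. ∎

## Appendix A. The second coefficient for a particle in a box

Let $H=-\partial_x^2+V_0$ on $[0,\pi]$ with Dirichlet conditions. Its eigenvalues are simple and $E_k=k^2+O(1)$, so (2.1) holds with $\alpha=1$. The eigenfunctions can be chosen real, and $e_k^2\to1/\pi$ weakly. Subtracting from $V$ its mean in $x$ does not change (2.2). Let $Y_n(x)$ be the Fourier coefficients in $\theta$ of the resulting function.

**Proposition A.1.** $\displaystyle\lim_{k\to\infty}4E_k\lambda_2(k)=\frac1\pi\sum_n\int_0^\pi|Y_n|^2\,dx.$

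*Proof.* We have $|V(n,j,k)|=|V(-n,j,k)|$. Pairing $n$ with $-n$ in (2.2) cancels the term linear in $n\omega$, and gives
$$\lambda_2(k)=-\sum_n\langle Y_ne_k,\Gamma_kY_ne_k\rangle+O(k^{-3}).$$
Fix $n$. Write $Y=Y_n$, $u=e_k$ and $G(x)=\int_0^xY$. Since $G(0)=G(\pi)=0$, the function $y=2Gu'-Yu$ satisfies the Dirichlet conditions. Direct differentiation gives
$$(H-E_k)y=4E_kYu+(Y''-4YV_0-2GV_0')u.$$
Apply $\Gamma_k$, which has norm $O(1/k)$, and take the scalar product with $Yu$:
$$4E_k\langle Yu,\Gamma_kYu\rangle=\langle Yu,y\rangle-\langle Yu,u\rangle\langle u,y\rangle+O(1/k).$$
Integration by parts yields
$$\langle u,y\rangle=-2\int Yu^2\to0,\qquad\langle Yu,y\rangle=-\int\big((\bar YG)'+|Y|^2\big)u^2\to-\frac1\pi\int|Y|^2.$$
All terms are bounded by $C\|Y_n\|_{C^2}^2$, so we may sum over $n$. ∎

Thus (2.3) holds with $L=3$ unless $V$ is independent of $x$. In that case the Floquet spectrum is pure point for every $\beta$.

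## Appendix B. A perturbation with continuous spectrum at every non-zero coupling

Let $He_k=k^2e_k$ and $\omega=1$. Let $Ae_k=b_ke_k$, where the $b_k$ are distinct and form a dense subset of $[0,1]$. The vector $\varphi=\sum e^{-k}e_k$ is cyclic for $A$. By the theorem of del Rio, Makarov and Simon [10], for a dense $G_\delta$ set of real $c$ the operator $B=A+c\langle\varphi,\cdot\,\rangle\varphi$ has no eigenvalue in $[0,1]$. It has at most one eigenvalue elsewhere, so it has continuous spectrum.

Put $V(\theta)=e^{-i\theta H}Be^{i\theta H}$. This function is $2\pi$-periodic. It is smooth, because $A$ commutes with $H$ and $\varphi$ decays exponentially. The propagator of $H+\beta V(t)$ is $e^{-itH}e^{-it\beta B}$. The monodromy operator $e^{-2\pi i\beta B}$ therefore has continuous spectrum for every $\beta\ne0$.

In this example $V(n,j,k)=0$ unless $n=k^2-j^2$, so $\lambda_2(k)=0$ for all $k$. Hypothesis (2.3) cannot be removed from Theorem 2.2.
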